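\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{Moments of the Ihara $\zeta$ function of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All even moments of the reciprocal Ihara $\zeta$ function of a random $v$-regular graph are computed asymptotically on the critical circle, for every fixed $v\ge3$. They have the form which Keating and Snaith conjectured for the Riemann $\zeta$ function: a moment of the circular orthogonal ensemble, multiplied by an Euler product over cycles. Shifted moments are obtained as well, and magnetic phases on the bonds change the ensemble to the unitary one. The proof rests on a sharp inequality for powers in the exterior algebra, whose only extremizers are Gaussians.
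\end{abstract}

\section{Introduction and preliminaries}

Quantum chaos describes a spectrum in two ways. A $\zeta$ function builds it from periodic orbits, and Random Matrix Theory predicts its statistics without reference to them. Smilansky \cite{Sm} carried the first description over from quantum graphs \cite{KS} to discrete Laplacians, and related it to the $\zeta$ function of Ihara \cite{Ihara}. Regular graphs then became a testing ground for comparing the two \cite{OGS,OS}. For the \emph{zeros} of the secular function the comparison has now been made. The random matrix statistics observed in \cite{JMRR} were proved for random graphs of fixed valency at the spectral edge \cite{HMY} and, very recently, in the bulk \cite{OAI,HHW}.

The \emph{values} of the secular function involve all spectral scales at once, so that both descriptions must appear in one formula. For the Riemann $\zeta$ function this formula is the moment conjecture of Keating and Snaith \cite{KeSn,CFKRS}: the $2k$-th moment on the critical line should be a random matrix moment times a product over primes. Its analogue for quadratic $L$-functions over function fields is known when the constant field is large enough in terms of the order of the moment \cite{BDPW}. The present work proves the conjectured form for regular graphs, for every $k$ and every valency. Some definitions are needed to state the result.

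A $v$-regular graph has $V$ vertices, $B=Vv/2$ bonds, a connectivity matrix $C$ and a Laplacian $vI-C$. Throughout, $v\ge3$ is fixed and $q=v-1$. The Ihara $\zeta$ function is a product over the primitive periodic orbits $p$ without back-scatter, and satisfies \cite{Ihara,ST}
\begin{equation}
\zeta(u)^{-1}=\prod_p(1-u^{|p|})=(1-u^2)^{B-V}\det(I-uC+qu^2I).
\end{equation}
Points of the \emph{critical circle} correspond to points of the spectral band through
\[
u=q^{-1/2}e^{i\alpha},\qquad \mu=2\sqrt q\cos\alpha,\qquad 0<\alpha<\pi .
\]
Define the real, normalized secular function
\begin{equation}\label{Z}
Z(\mu)=t^{-V}\kappa(\mu)^{B-V}\det(\mu I-C),\qquad
t=\frac{q^{q/2}}{v^{(v-2)/2}},\quad \kappa(\mu)=\sqrt{1-\mu^2/v^2}.
\end{equation}
Since $|1-u^2|=v\kappa/q$, one has $|Z(\mu)|=|\zeta(u)|^{-1}$. The function $\zeta_S^{-1}$ of \cite{Sm} also differs from $Z$ only by an explicit deterministic factor. Put
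\begin{equation}
\bar d(\mu)=\frac{v\sqrt{4q-\mu^2}}{2\pi(v^2-\mu^2)},\qquad
N=Vv\,\frac{4q-\mu^2}{v^2-\mu^2}.
\end{equation}
The first is the Kesten--McKay density. The second is the size of a unitary matrix whose mean level spacing equals that of the graph in the variable $\alpha$.

Two ensembles are considered. For $\beta=1$ the graph is uniform among simple $v$-regular graphs on $V$ vertices. For $\beta=2$ its bonds carry in addition independent uniform phases, $C_{ij}=\overline{C_{ji}}=e^{i\theta_{ij}}$, as in \cite{OGS}. Then $\zeta$ is the $L$-function of a random character.

The random matrix ingredients are the constants
\begin{equation}
g_k=\prod_{j=1}^k\frac{(2j-1)!}{(2k+2j-1)!}\quad(\beta=1),\qquad
g_k=\prod_{j=1}^k\frac{(j-1)!}{(k+j-1)!}\quad(\beta=2),
\end{equation}
and the functions
\begin{equation}
I_k(x)=\int \exp\Big(i\pi\sum_{a=1}^{2k}x_aQ_{aa}\Big)\,dQ .
\end{equation}
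Here $dQ$ is the invariant probability measure on the Grassmannian of $2k\times2k$ Hermitian matrices with $k$ eigenvalues $+1$ and $k$ eigenvalues $-1$. The entries are quaternions for $\beta=1$ and complex numbers for $\beta=2$. The $2k$-th absolute moment of the characteristic polynomial of the circular ensemble of size $N$ is asymptotic to $g_kN^{2k^2/\beta}$ \cite{KeSn}.

The orbits enter as follows. A cycle of length $\ell$, taken in both directions, contributes to $|\zeta(u)|^{-2k}$ the mean factor $w(u^\ell)$, where
\begin{equation}\label{w}
w(z)=\big\langle|1-e^{i\theta}z|^{2k}|1-e^{-i\theta}z|^{2k}\big\rangle_\theta=\sum_{i,j=0}^{2k}c_{ij}z^i\bar z^j ,
\end{equation}
with $\theta=0$ for $\beta=1$ and $\theta$ uniform for $\beta=2$. The numbers of cycles of lengths $\ell\ge3$ are asymptotically independent Poisson variables with means $q^\ell/2\ell$ \cite{Bol}. For small $|u|$ the mean Euler product of this Poisson model is
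\begin{equation}\label{euler}
\exp\sum_{\ell\ge3}\frac{q^\ell}{2\ell}\big(w(u^\ell)-1\big)
=e^{-b}\prod_{(i,j)\ne(0,0)}|1-qu^i\bar u^j|^{-c_{ij}/2},\qquad
b=\sum_{\ell=1}^2\frac{q^\ell}{2\ell}\big(w(u^\ell)-1\big).
\end{equation}
On the critical circle only the factor with $(i,j)=(1,1)$ is singular. Let $a_k(u)>0$ be the right-hand side with this factor omitted.

\begin{theorem}\label{main}
Fix $v\ge3$, $k\ge1$, $\beta\in\{1,2\}$ and $|\mu|<2\sqrt q$. As $V\to\infty$ with $Vv$ even, uniformly for real $x_1,\dots,x_{2k}$ in a bounded set,
\begin{equation}\label{result}
\E\prod_{a=1}^{2k}Z\Big(\mu+\frac{x_a}{V\bar d(\mu)}\Big)
=a_k(u)\,g_k\,N^{2k^2/\beta}\,\big(I_k(x)+o(1)\big).
\end{equation}
In particular $\E\,|\zeta(u)|^{-2k}\sim a_k(u)\,g_k\,N^{2k^2/\beta}$.
\end{theorem}

For example, when $\beta=k=1$,
\[
\E\,|\zeta(u)|^{-2}\sim \frac{e^{-b}(v-\mu)^2}{\sqrt{(v-2)(4q-\mu^2)}}\,\frac{N^2}6,
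\qquad I_1(x,0)=3\,\frac{\sin\pi x-\pi x\cos\pi x}{(\pi x)^3}.
\]
Correlations of this kind were proposed as a signature of chaos in \cite{KKS}. They are known for the Gaussian ensembles \cite{BH}, where the same functions $I_k$ occur, and for Hermitian Wigner matrices \cite{GK,Shch}. For sparse Erd\H os--R\'enyi matrices, Afanasiev \cite{Af} treated two factors at fixed mean degree, and any even number when the degree grows. For regular graphs of fixed valency we know of earlier results only on first moments \cite{GG,MSS}. Theorem \ref{main} does not follow from the convergence of the local statistics, since for $k\ge2$ the moments are carried by events of polynomially small probability. None of \cite{HMY,OAI,HHW} is used below.

The average over graphs will be written as an integral over an order parameter, following an idea from the physics of random graphs and sparse matrices \cite{MF,BCP}. In such calculations, and in the related theory for quantum graphs \cite{GA}, the difficulty is to prove that the expected saddle points dominate all others. At fixed valency there is no small parameter to help. The difficulty is removed by the following result, in which $\int d\xi$ denotes the top coefficient and the monomials are orthonormal.

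\begin{theorem}\label{ineq}
Let $v\ge3$. Every even element $\phi$ of the complex exterior algebra on $\xi_1,\dots,\xi_{2n}$ satisfies
\begin{equation}
\Big|\int d\xi\;\phi^v\Big|\le t^n\,\|\phi\|^v .
\end{equation}
Equality holds if and only if $\phi=c\exp(\frac12\xi^TR\xi)$, with $R$ antisymmetric and $qRR^*=I$.
\end{theorem}

This is an anticommuting relative of Lieb's theorem on Gaussian maximizers \cite{Lieb}. Its role resembles that of the entropy inequality of Backhausz and Szegedy \cite{BS} in the study of eigenvectors. It is proved in the next section, and Theorem \ref{main} is derived from it in Section 3. The last section relates the result to the classical dynamics on the graph.

\section{A sharp inequality in the exterior algebra}

Write $\xi_I$ for the ordered monomials. The inner product is antilinear in its first argument. The adjoint of multiplication by $\xi_a$ is the left derivative $\partial_a$, and $f^\dagger$ is obtained from $f$ by conjugating the coefficients and reversing all products. Different copies of the generators anticommute, and $\xi\cdot\eta=\sum_a\xi_a\eta_a$. We use the standard facts that a Gaussian integral is a Pfaffian, that
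\begin{equation}\label{repro}
e^{\xi\cdot\eta}=\s\sum_I\xi_I\,\eta_I^\dagger ,
\end{equation}
and that an operator $f\mapsto\int d\xi\,k(\eta,\xi)f(\xi)$ with an even kernel has supertrace $\int d\xi\,k(\xi,\xi)$. The supertrace $\str$ is the trace on the even part minus the trace on the odd part.

The proof of Theorem \ref{ineq} compares two estimates for an integral around a ring. The upper one comes from determinants of auxiliary random graphs.

\begin{lemma}
Let $\ell\ge4$ be even, let $\epsilon_i=\pm1$, and let $g_{ij}$ be even elements of norm one. With $\xi^{\ell+1}=\xi^1$, put
\[
\Theta=\int\prod_{i=1}^\ell d\xi^i\;e^{\epsilon_i\xi^i\cdot\xi^{i+1}}\prod_{j=1}^{v-2}g_{ij}(\xi^i).
\]
Then, as $\ell\to\infty$ and uniformly in the $\epsilon_i$ and $g_{ij}$,
\begin{equation}\label{ring}
|\Theta|\le t^{n\ell}\big(1+(2n+o(1))\,q^{-\ell/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
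\step{I. Positivity.}
Take $p$ copies of the ring, with $v-2$ legs at each vertex. A leg $h$ has a type $(i,j)$ and is attached to a vertex $o(h)$. Let $a(\xi)$ be the sum of the exponents $\epsilon_i\xi^i\cdot\xi^{i+1}$ over all copies. Give each leg its own $2n$ generators $\theta^h$, and consider two elements of the algebra generated by all of them:
\[
T=\int d\xi\,\exp\Big(a(\xi)+\sum_h\theta^h\cdot\xi^{o(h)}\Big),\qquad G=\prod_hg_h^\dagger(\theta^h).
\]
By (\ref{repro}), $\langle G,T\rangle=\Theta^p$, and $\|G\|=1$. Let $\pi$ permute the $p$ legs of each type, independently and uniformly. It induces a unitary operator $U_\pi$, which fixes $G$ because the $g_h$ are even. The average of $U_\pi$ is an orthogonal projection, so
\begin{equation}\label{pos}
|\Theta|^{2p}\le\E\,\langle T,U_\pi T\rangle .
\end{equation}
Expand $T$ and $U_\pi T$ by (\ref{repro}); their coefficients are real. Reverse the order of all products in the integrand of the first. This turns $a$ into $-a$ and changes the integral by a fixed sign. Summing again by (\ref{repro}) gives
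\[
\langle T,U_\pi T\rangle=\pm\int d\xi\,d\eta\,
\exp\Big(-a(\xi)+a(\eta)+\sum_h\xi^{o(h)}\cdot\eta^{o(\pi^{-1}h)}\Big)=\pm(\det X_\pi)^n .
\]
Here $X_\pi$ is a real antisymmetric matrix of size $2p\ell$. It is a signed connectivity matrix of the $v$-regular multigraph in which the $p$ rings are joined along their legs to $p$ mirror rings. Its norm is at most $v$, and its eigenvalues are imaginary. Hence $|\det X_\pi|\le\det(\varepsilon+X_\pi)$ for every $\varepsilon>0$.

\step{II. Passage to an infinite graph.}
This step uses the familiar upper semicontinuity of determinants under local convergence \cite{Luck}. Contracting the rings leaves a union of $\ell(v-2)$ independent random bipartite matchings. Fix $r$. The expected number of families of $m$ disjoint circuits of length at most $2r+1$ in this graph is at most $A^m/m!$, for a constant $A$ and all $m$ up to a small multiple of $p$. If $\delta p$ rings lie within distance $r$ of such a circuit, there is a family with $m$ proportional to $p$. This event therefore has probability at most $e^{-cp\log p}$. Since $|\det X_\pi|\le v^{2p\ell}$, it is negligible in (\ref{pos}).

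Outside this event, all but a fraction $O(\delta)$ of the vertices have the same $r$-neighbourhood as in the infinite graph whose rings are joined in a tree pattern. Let $X$ be the corresponding operator. Up to conjugation by signs, it is determined by the product of the entries around each ring. As $\ell$ is even, this product is the same for rings and mirror rings, and for both orientations. All vertices are therefore equivalent. Put $L(\varepsilon)=\frac12[\log(\varepsilon^2-X^2)]_{oo}$. Approximate $\log(\varepsilon^2+x^2)$ by polynomials on $[-v,v]$, and let $p\to\infty$ and then $\delta\to0$. The result is
\begin{equation}\label{L}
|\Theta|\le e^{n\ell L(\varepsilon)}\qquad(\varepsilon>0).
\end{equation}

\step{III. The determinant of the infinite graph.}
Delete a bond joining two rings, and let $y=y(\varepsilon)\in(0,1/\varepsilon]$ be the diagonal entry of $(\varepsilon+X)^{-1}$ at one of its ends in the remaining graph. Put $s=\varepsilon+(v-2)y$, and let $X_0$ be the matrix of one ring. Taking Schur complements onto a ring, and onto the two ends of a joining bond, gives
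\[
L'(\varepsilon)=[(\varepsilon+X)^{-1}]_{oo}=\frac1\ell\tr(s+X_0)^{-1}=\frac y{1+y^2}.
\]
Consequently
\[
L(\varepsilon)=\frac1\ell\log\det(s+X_0)-\frac{v-2}2\log(1+y^2),
\]
because both sides have the same derivative and are $\log\varepsilon+o(1)$ at infinity.

Write $s=x^{-1}-x$ with $0<x<1$. The eigenvalues of $X_0$ are $2i\sin\psi$, where $e^{i\ell\psi}$ is a fixed sign. Also $s+2i\sin\psi=x^{-1}(1+xe^{i\psi})(1-xe^{-i\psi})$. Thus $\det(s+X_0)\le x^{-\ell}(1+x^\ell)^2$, and
\[
L(\varepsilon)\le f(x)+\frac2\ell x^\ell+\frac\varepsilon2,\qquad
f(x)=-\log x-\frac{v-2}2\log(1+Y^2),\quad Y=\frac{s}{v-2}.
\]
The derivative of $f$ with respect to $Y$ is $(v-2)\big[(s^2+4)^{-1/2}-Y/(1+Y^2)\big]$. This is a positive multiple of
\[
(1+Y^2)^2-Y^2(s^2+4)=(1-qY^2)\big(1+(v-3)Y^2\big).
\]
So $f$ is unimodal, with a nondegenerate maximum $\log t$ at $x_0=q^{-1/2}$, and $f(x)\le\log t-c(x-x_0)^2$ on $(0,1)$. For $x\le x_0+\ell^{-2}$ we have $x^\ell\le(1+o(1))x_0^\ell$. For larger $x$ we have $2x^\ell/\ell\le c(x-x_0)^2$ once $\ell$ is large. Therefore
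\[
\limsup_{\varepsilon\to0}L(\varepsilon)\le\log t+\frac2\ell(1+o(1))\,q^{-\ell/2},
\]
and (\ref{ring}) follows from (\ref{L}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
Write $P(\phi)=\int d\xi\,\phi^v$. A unitary change of generators brings each of the stated Gaussians to the form $c\prod_a(1+q^{-1/2}\xi_{2a-1}\xi_{2a})$, for which equality is immediate. The maximum $M$ of $|P|$ on even unit vectors is therefore at least $t^n$. Any maximizer $\phi$ satisfies the stationarity condition
\begin{equation}\label{EL}
\int d\xi\,f\phi^q=P(\phi)\,\langle\phi,f\rangle
\end{equation}
for even $f$. For odd $f$ both sides vanish. Choose the phase of $\phi$ so that $P(\phi)=M$, and let $S$ be multiplication by $\phi^{v-2}$.

\step{The upper estimate.}
The operator $(\cF f)(\eta)=\int d\xi\,e^{\xi\cdot\eta}f(\xi)$ is a signed permutation of the monomials, with $\cF\xi_a=-\partial_a\cF$ and $\cF\partial_a=-\xi_a\cF$. Hence $\cF^2=\pm1$ and $S^*=\pm\cF\,(\phi^\dagger)^{v-2}\cF$. A trace is turned into a supertrace by inserting $f(\xi)\mapsto f(-\xi)$, which changes the sign in the exponent of one kernel. Thus $\tr(S^*S)^{\ell/2}$ is, up to sign, an integral $\Theta$ with $g_{ij}$ equal alternately to $\phi$ and $\phi^\dagger$. It obeys (\ref{ring}).

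\step{The lower estimate.}
The functional $f\mapsto\int d\xi\,fh$ has norm $\|h\|$, so (\ref{EL}) gives $\|S\phi\|=M$. On the odd part define an antilinear operator $A$ by
\[
\langle Ag,f\rangle=\int d\xi\,fg\,\phi^{v-2}.
\]
Then $\|Ag\|=\|Sg\|$ and $\langle Ag,f\rangle=-\langle Af,g\rangle$. For odd $f$, (\ref{EL}) and an integration by parts give
\begin{align*}
\int d\xi\,f\,\xi_a\phi^q&=-M\langle\phi,\xi_af\rangle=-M\langle\partial_a\phi,f\rangle,\\
\int d\xi\,f\,(\partial_a\phi)\,\phi^{q-1}&=\frac1q\int d\xi\,(\partial_af)\,\phi^q=\frac Mq\langle\xi_a\phi,f\rangle .
\end{align*}
That is,
\begin{equation}\label{A}
A(\xi_a\phi)=-M\,\partial_a\phi,\qquad A(\partial_a\phi)=\frac Mq\,\xi_a\phi .
\end{equation}
Let $\mathcal E$ be the span of the $4n$ vectors $\xi_a\phi$ and $\partial_a\phi$. On $\mathcal E$ we have $A^2=-M^2/q$, and so
\begin{equation}\label{iso}
\|Sg\|^2=\|Ag\|^2=-\langle A^2g,g\rangle=\frac{M^2}q\|g\|^2\qquad(g\in\mathcal E).
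\end{equation}
Apply Jensen's inequality to $\phi$ and to an orthonormal basis of $\mathcal E$. Together with the upper estimate, this yields
\[
M^\ell\big(1+q^{-\ell/2}\dim\mathcal E\big)\le\tr(S^*S)^{\ell/2}\le t^{n\ell}\big(1+(2n+o(1))q^{-\ell/2}\big).
\]
Let $\ell\to\infty$. The leading order gives $M=t^n$, and the next order gives $\dim\mathcal E\le2n$.

\step{The extremizers.}
For $c\in\mathbb C^{2n}$, (\ref{A}) and (\ref{iso}) show that $\|\sum c_a\xi_a\phi\|^2=q\|\sum\bar c_a\partial_a\phi\|^2$. By the anticommutation relations these two squared norms add up to $|c|^2$. The $\xi_a\phi$ are therefore orthogonal with squared norm $q/v$, and the $\partial_a\phi$ are orthogonal with squared norm $1/v$. Each family is a basis of $\mathcal E$, so
\[
\partial_a\phi=\sum_bR_{ab}\,\xi_b\phi,\qquad qRR^*=I .
\]
These equations determine $\phi$, degree by degree, from its constant term $\phi_0$. Thus $\phi_0\neq0$. The constant term of $\partial_b\partial_a\phi$ is $R_{ab}\phi_0$, so $R$ is antisymmetric. Hence $\phi=\phi_0\exp(\frac12\xi^TR\xi)$.
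\end{proof}

\section{Secular functions and their moments}

Theorem \ref{main} is first proved for $\beta=1$. The changes needed for $\beta=2$ are given afterwards. Put
\[
n=2k,\qquad \rho=\mu/v,\qquad \kappa=\kappa(\mu),\qquad y_a=x_a/\bar d(\mu),
\]
and let $W=\prod_aZ(\mu+y_a/V)$. Until step V the graph is obtained by pairing the $2B$ half-bonds uniformly at random. A loop contributes $2$ to the diagonal of $C$.

\step{I. The bond kernel.}
Group the generators in $n$ pairs, and set
\[
s_a=\xi_{2a-1}\xi_{2a},\qquad \omega_a=\xi_{2a-1}\xi'_{2a}+\xi'_{2a-1}\xi_{2a}.
\]
Define the antisymmetric matrix $J$ by $\sum s_a=\frac12\xi^TJ\xi$, so that $\sum\omega_a=\xi^TJ\xi'$. Write each determinant as a Gaussian integral, with one pair of generators at every vertex. Distribute $\mu$ equally among the $v$ half-bonds of each vertex, and rescale the generators by $\kappa^{-1/2}$. With the normalization (\ref{Z}) this gives
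\begin{equation}\label{network}
W=\gamma\,t^{-nV}\int\prod_i d\xi^i\,\Omega(\xi^i)\prod_{\text{bonds }(i,j)}K(\xi^i,\xi^j),
\end{equation}
where
\begin{equation}\label{K}
K(\xi,\xi')=\prod_a\kappa\,e^{(\rho s_a+\rho s_a'-\omega_a)/\kappa}
=\prod_a\big[\kappa+\rho(s_a+s_a')-\kappa s_as_a'-\omega_a\big],
\end{equation}
and the shifts enter through
\begin{equation}\label{gamma}
\Omega=\exp\sum_a\frac{y_as_a}{\kappa V},\qquad
\gamma=\prod_a\Big(\frac{\kappa(\mu+y_a/V)}\kappa\Big)^{B-V}
\longrightarrow\exp\Big(-\frac{(v-2)\rho}{2v\kappa^2}\sum_ay_a\Big).
\end{equation}

Expand $K=\sum K_{IJ}\xi_I\xi'_J$. Since $\rho^2+\kappa^2=1$, each factor in (\ref{K}) has a unitary coefficient matrix, and so has $K$. The matrix $(K_{IJ})$ is symmetric on even monomials and antisymmetric on odd ones, and does not mix them. Hence
\[
\cR=\Big\{\phi\text{ even}:\ \phi_I=\sum_JK_{IJ}\bar\phi_J\Big\}
\]
is a real Euclidean space of dimension $D=2^{2n-1}$, whose complexification is the even part. A standard Gaussian vector in $\cR$ has $\langle\phi_I\phi_J\rangle=K_{IJ}$. The compact symplectic group $Sp(n)$, acting on the generators, preserves $K$, $P$, $\cR$ and the norm.

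\step{II. The average over pairings.}
Add to this Gaussian vector an element $\theta=\sum_{|I|\text{ odd}}\theta_I\xi_I$. Its coefficients are anticommuting Gaussian variables with $\langle\theta_I\theta_J\rangle=-K_{IJ}$. The sum $\Phi=\phi+\theta$ is even in the total algebra, and $\langle\Phi(\xi)\Phi(\xi')\rangle=K(\xi,\xi')$. By Wick's formula, the sum of $\prod K$ over all pairings is $\langle\prod_i\Phi(\xi^i)^v\rangle$.

For use in step V, condition on a fixed, possibly empty, set $H$ of $e$ prescribed pairs, which touch $h$ vertices. Put
\[
P_\Omega(\Phi)=\int d\xi\,\Omega\,\Phi^v,\qquad
P_{H,\Omega}(\Phi)=\int\prod_{i\in H}d\xi^i\,\Omega(\xi^i)\,\Phi(\xi^i)^{v-\deg_Hi}\prod_{(i,j)\in H}K(\xi^i,\xi^j),
\]
and write $P_H$ when $\Omega=1$. From (\ref{network}),
\[
\E[W\mid H]=\frac{\gamma\,t^{-nV}}{(2B-2e-1)!!}\,\big\langle P_\Omega(\Phi)^{V-h}P_{H,\Omega}(\Phi)\big\rangle .
\]
The polynomial being averaged is homogeneous of degree $2B-2e$. Rescale $\phi$ by $\sqrt{2B}$ and use Stirling's formula. With $\Phi=\phi+\theta/\sqrt{2B}$ now,
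\begin{equation}\label{integral}
\E[W\mid H]=\frac{\gamma(1+o(1))}{\sqrt2}\Big(\frac B\pi\Big)^{D/2}
\int_\cR d\phi\;e^{-B(\|\phi\|^2-1)}\,t^{-nV}\big\langle P_\Omega(\Phi)^{V-h}P_{H,\Omega}(\Phi)\big\rangle_\theta .
\end{equation}
The dimension of this integral does not depend on $V$. The expansion in $\theta$ stops after a bounded number of terms, and each term of $P_\Omega(\Phi)-P(\phi)$ carries a factor $O(1/V)$. By Theorem \ref{ineq},
\[
t^{-n}|P(\phi)|\,e^{-v(\|\phi\|^2-1)/2}\le\|\phi\|^ve^{-v(\|\phi\|^2-1)/2}\le1 .
\]
Up to an exponentially small error, (\ref{integral}) can therefore be restricted to any neighbourhood of the unit vectors in $\cR$ which are extremal in Theorem \ref{ineq}. There the integrand is $e^{-B(\|\phi\|^2-1)}(P(\phi)/t^n)^V$ times an amplitude which converges uniformly to
\begin{equation}\label{amp}
\frac{P_H(\phi)}{P(\phi)^h}\;
\exp\Big(\sum_a\frac{y_a}{\kappa P(\phi)}\int d\xi\,s_a\phi^v\Big)\;
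\Big\langle\exp\Big(\frac q{2P(\phi)}\int d\xi\,\theta^2\phi^{v-2}\Big)\Big\rangle_\theta .
\end{equation}

\step{III. The saddle points.}
Take $f=K(\xi',\cdot)$ in (\ref{EL}). It shows that an extremal unit vector lies in $\cR$ if and only if
\begin{equation}\label{fp}
\int d\xi\,K(\xi',\xi)\,\phi(\xi)^q=P(\phi)\,\phi(\xi').
\end{equation}
By Theorem \ref{ineq}, $\phi=c\exp(\frac12\xi^TJY\xi)$ with $JY$ antisymmetric and $qYY^*=I$. The left side of (\ref{fp}) is then a Gaussian integral. Its constant term must not vanish, so $\rho+q\kappa Y$ is invertible. Completing the square gives $\kappa Y=\rho-(\rho+q\kappa Y)^{-1}$. In terms of $\Gamma=\rho-\kappa Y$ this reads
\begin{equation}\label{Gamma}
q\Gamma+\Gamma^{-1}=\mu .
\end{equation}
The matrix $\Gamma$ is normal, and its eigenvalues are $u$ and $\bar u$. Hence
\[
\Gamma=\re u+i(\im u)\,Q,\qquad Q=Q^*=Q^{-1},\qquad JQ\text{ antisymmetric}.
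\]
These conditions say that $Q$ is an $n\times n$ quaternionic Hermitian involution. It can be diagonalized by $Sp(n)$.

Conversely, choose each $u_a$ equal to $u$ or $\bar u$, and put
\begin{equation}\label{diag}
\phi=\prod_ac_a(1+r_as_a),\qquad r_a=\frac{\rho-u_a}\kappa,\qquad c_a^2=\frac1{vu_ar_a}.
\end{equation}
Then $|r_a|^2=1/q$ and $\|\phi\|=1$, and (\ref{fp}) is checked directly from (\ref{K}). Let $\mathcal G_j$ be the $Sp(n)$ orbit of such a vector with exactly $j$ of the $u_a$ equal to $u$. It is a quaternionic Grassmannian of dimension $4j(n-j)$. The constant term of $\phi$ is nonzero and fixed along the orbit, so $\mathcal G_j$ and $-\mathcal G_j$ are disjoint. The dominant points of (\ref{integral}) thus form the manifolds $\pm\mathcal G_j$, $0\le j\le n$. The two signs contribute equally. For $j=k$ the $c_a$ can be taken in conjugate pairs, and then $P=t^n$ on $\mathcal G_k$.

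\step{IV. Fluctuations.}
At the point (\ref{diag}) define
\[
(\cT f)(\xi')=\frac1{P(\phi)}\int d\xi\,K(\xi',\xi)\,\phi(\xi)^{v-2}f(\xi).
\]
Then $\cT\phi=\phi$, and the definition of $\cR$ gives
\begin{equation}\label{sym}
\int d\xi\,fg\,\phi^{v-2}=P(\phi)\,\langle f,\cT g\rangle\qquad(f,g\in\cR).
\end{equation}
The operator $\cT$ is a tensor product over the $n$ pairs. For one pair, $\phi^{v-2}/P(\phi)=u_a(1+(v-2)r_as_a)$. Integration against $K$ fixes both generators, and acts on the span of $1$ and $s_a$ with determinant $\rho^2+\kappa^2=1$. The eigenvalues for one pair are therefore $u_a,u_a$ on the odd part and $1,u_a^2$ on the even part. By the symmetry of (\ref{sym}), the eigenvector for $u_a^2$ is the real unit vector orthogonal to $\phi$.

Products of these vectors form an orthonormal eigenbasis. The conjugation which defines $\cR$ permutes its even members up to phases, and preserves their eigenvalues. So $\cT$ is diagonal in an orthonormal basis of $\cR$. Its eigenvalues on the whole algebra are
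\[
u^m\bar u^{m'}\quad\text{with multiplicity}\quad\binom{2j}m\binom{2n-2j}{m'},
\]
and the parity of the eigenvector is that of $m+m'$. In particular
\begin{equation}\label{str}
\str\cT^\ell=|1-u^\ell|^{4k}=w(u^\ell)\qquad\text{on }\mathcal G_k.
\end{equation}

Displace $\phi$ by $\delta_0\phi+\delta$, with $\delta\in\cR$ orthogonal to $\phi$. By (\ref{sym}), the exponent $V\log P-B\|\phi\|^2$ has no linear term, and its quadratic term is
\[
-B\big[\,2\delta_0^2+\langle\delta,(1-q\cT)\delta\rangle\,\big].
\]
The operator $1-q\cT$ vanishes only for $(m,m')=(1,1)$. This eigenspace has dimension $4j(n-j)$, so it is the tangent space of $\mathcal G_j$. All other even eigenvalues on $\phi^\perp$ have positive real part. Indeed $qu^2=e^{2i\alpha}\ne1$, and $|qu^m\bar u^{m'}|<1$ for $m+m'\ge4$. Laplace's method therefore applies in the normal directions. The contribution of $\mathcal G_j$ is $O(V^{2j(n-j)})$, and only $j=k$ survives at leading order. It consists of the following factors.

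(a) The radial integral gives $1/\sqrt2$. Together with the two signs, it cancels the prefactor $1/\sqrt2$ in (\ref{integral}).

(b) Each remaining normal direction, with eigenvalue $\tau$, gives $(1-q\tau)^{-1/2}$ with the principal branch. For the average over $\theta$ in (\ref{amp}), replace $q$ by a formal variable $z$ and apply Wick's formula. The connected diagrams are cycles, so the average equals
\[
\exp\Big(-\sum_{\ell\ge1}\frac{z^\ell}{2\ell}\tr\cT_{\rm odd}^{\,\ell}\Big)=\prod_{\tau\text{ odd}}(1-z\tau)^{1/2}.
\]
This is a polynomial in $z$, because the odd multiplicities are even, and we may set $z=q$. Combining conjugate eigenvalues, the even and odd factors together give $e^ba_k(u)$.

(c) The tangent directions give $(B/\pi)^{2k^2}$ times the volume of $\mathcal G_k$. At the point (\ref{diag}) a tangent vector is $\frac12(\xi^TJ\,dY\,\xi)\phi$, where $dY=-i\kappa^{-1}(\im u)\,dQ$ couples different pairs only. For generators in different pairs the vectors $\xi_a\xi_b\phi$ are orthogonal, with norm $q/v$. The induced metric is thus
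\[
\frac12\Big(\frac{q\im u}{v\kappa}\Big)^2\tr(dQ^2)=8\Big(\frac{q\im u}{v\kappa}\Big)^2ds^2 .
\]
The trace is that of a $2n\times2n$ complex matrix, and $ds^2=\frac1{16}\tr(dQ^2)$ is the standard metric of the Grassmannian. The standard volume is a ratio of volumes of unit spheres,
\[
\prod_{i=1}^k\frac{|S^{4(k+i)-1}|}{|S^{4i-1}|}=\pi^{2k^2}g_k .
\]
Since $8B(q\im u/v\kappa)^2=N$, the tangent directions give $g_kN^{2k^2}$.

(d) Let $\Pi_a$ project on the $a$-th pair of generators, so that $Q_{aa}=\frac12\tr\Pi_aQ$. Differentiating a Pfaffian and using $Y^{-1}=qY^*$ gives
\[
\frac1{\kappa P(\phi)}\int d\xi\,s_a\phi^v=\frac q{2v\kappa}\tr(\Pi_aY^*)
=\frac{(v-2)\rho}{2v\kappa^2}+i\pi\bar d(\mu)\,Q_{aa}.
\]
The first term cancels the limit of $\gamma$ in (\ref{gamma}). The second gives $I_k(x)$ after averaging over $\mathcal G_k$.

The ratio $p_H=P_H/P^h$ is invariant under $Sp(n)$, hence constant on $\mathcal G_k$. Altogether,
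\begin{equation}\label{cond}
\E[W\mid H]=\mathcal M\,\big(p_HI_k(x)+o(1)\big),\qquad \mathcal M=e^ba_k(u)\,g_kN^{2k^2}.
\end{equation}
If $H$ is a disjoint union of cycles, then by (\ref{str}) $p_H$ is the product of the $w(u^\ell)$ over their lengths.

\step{V. Removal of loops and parallel bonds.}
Call a loop, or a pair of parallel bonds between distinct vertices, a defect, and let $\Delta$ be the number of defects. Conditioned on $\Delta=0$, the pairing gives a uniform simple graph. The mean numbers of the two kinds of defects tend to $q/2$ and $q^2/4$, and $\mathbb P(\Delta=0)\to e^{-q/2-q^2/4}$ \cite{Bol}.

Write $\binom\Delta m$ as a sum over sets of $m$ defects, and apply (\ref{cond}) to the union $H$ of each set. The sets of a given shape have total probability $O(V^{h-e})$. If two defects share a vertex then $e>h$, so these sets are negligible. The vertex-disjoint sets give
\[
\E\Big[W\binom\Delta m\Big]=\mathcal M\Big(\frac{\nu^m}{m!}I_k(x)+o(1)\Big),\qquad
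\nu=\frac q2w(u)+\frac{q^2}4w(u^2).
\]
Now use
\[
\Big|\mathbf 1_{\Delta=0}-\sum_{i<m}(-1)^i\binom\Delta i\Big|\le\binom\Delta m,\qquad
|W|\le\frac1n\sum_aZ(\mu+y_a/V)^n .
\]
Each term in the last sum is a nonnegative product of the same type as $W$, with equal shifts. The truncation error is therefore at most $\mathcal M(\nu^m/m!+o(1))$. Letting $V\to\infty$ and then $m\to\infty$ gives
\[
\E[W\mathbf 1_{\Delta=0}]=\mathcal M\big(e^{-\nu}I_k(x)+o(1)\big).
\]
Divide by $\mathbb P(\Delta=0)$. Since $\nu-q/2-q^2/4=b$, this proves Theorem \ref{main} for $\beta=1$.

\step{Magnetic phases.}
Assign the charges $-1$ and $+1$ to $\xi_{2a-1}$ and $\xi_{2a}$. A phase on a bond multiplies each monomial in the first argument of $K$ by the power of that phase given by its charge. Averaging retains the block of $(K_{IJ})$ with charge zero, which is again symmetric and unitary. In step II, $\cR$ is replaced by its charge zero part, and $\theta$ is absent.

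The dominant points are those of step III which have charge zero. For them $Q$ commutes with the charge, and so is a complex Hermitian $n\times n$ involution. They form complex Grassmannians of dimensions $2j(n-j)$. In step IV, $\cT$ is restricted to charge zero. The eigenvalue $u\bar u$ then has multiplicity $2j(n-j)$, as required, and for $j=k$ one gets $\tr\cT^\ell=w(u^\ell)$ with the average (\ref{w}) over $\theta$. The metric in (c) is unchanged, and the standard volume is
\[
\prod_{i=1}^k\frac{|S^{2(k+i)-1}|}{|S^{2i-1}|}=\pi^{k^2}g_k .
\]
The tangent directions thus give $g_kN^{k^2}$. Items (a) and (d) and step V are unchanged. This completes the proof of Theorem \ref{main}. \qed

\section{Classical dynamics and the Euler product}

The classical evolution attached to a regular graph in the last section of \cite{Sm} is the random walk on directed bonds without back-scatter. Its secular function is $\zeta(z/q)^{-1}$, and the equilibrium state produces a zero at $z=1$. At $z=q|u|^2$ this zero is the factor $1-q|u|^2$ of (\ref{euler}), which arises when an orbit is paired with itself or with its reverse. It is the only singularity of the mean Euler product on the critical circle.

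Theorem \ref{main} shows how the quantum problem removes this singularity. The $4k^2/\beta$ modes which carry it become the tangent directions of a compact Grassmannian, and
\[
(1-q|u|^2)^{-2k^2/\beta}\quad\text{is replaced by}\quad g_kN^{2k^2/\beta}.
\]
The same replacement occurs for the circular ensembles. Every other factor of the Euler product survives unchanged. Periodic orbits thus determine the system-specific part of each moment, and Random Matrix Theory determines the rest.

Several questions remain. The theorem concerns the average over graphs, at a fixed point inside the band. It does not decide whether a spectral gap forces the same law on a given sequence of graphs with random phases. It also does not cover fractional moments, or ratios of secular functions. Ratios would give access to the form factor at the Heisenberg time, and to the conjecture of Oren and Smilansky \cite{OS} on the variance of the number of long periodic orbits. They require commuting variables as well, for which the order parameter has infinitely many components.

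\end{document}
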